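\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{enumerate}

\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\adj}{adj}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\KK}{{\mathbb K}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\ve}{\varepsilon}
\newcommand{\st}{\mid}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title{A singly exponential local B\'ezout theorem\\
with applications to Noetherian functions,\\
fewnomials, and chemical reaction networks}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

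\begin{abstract}
We bound the number of solutions of a polynomial system on a small piece of a leaf of commuting polynomial vector fields. The bound is singly exponential in the dimension and polynomial in the degree, with the optimal exponent of the degree in the real case. It holds for all systems of a given degree at once, including arbitrary perturbations of systems with non-isolated solutions. For integrable Noetherian chains, this answers Khovanskii's problem on deformations with a singly exponential bound. For arbitrary chains, it gives a bound of the same shape as that of Gabrielov and Khovanskii for isolated intersections. For fewnomial systems, the factor $2^{k(k-1)/2}$ in the bound of Bihan and Sottile can locally be replaced by $2^{O(k\log k)}$, in any number of variables. The proof rests on an exact rule of signs for the solutions that converge to a point.
\end{abstract}

\section{Introduction}

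Descartes' rule bounds the number of positive roots of a polynomial without reference to its degree. For systems in several variables, M\"uller, Feliu, Regensburger, Conradi, Shiu, and Dickenstein~\cite{MFRCSD} characterized by sign conditions the families of generalized polynomial maps that are injective for all positive parameters. These are exactly the families whose Jacobian matrices are never singular. Every other family has singular points, and the next question is how many solutions can gather at such a point.

If the point is an isolated solution, its multiplicity gives a bound. If it lies on a curve or a larger set of solutions, then it has no finite multiplicity, and yet a perturbation can split off many isolated solutions. The known general estimates for this case contain Khovanskii's factor $2^{k(k-1)/2}$, or are larger still. We prove a singly exponential estimate. The argument uses only that monomials solve polynomial differential equations, and we present it in that generality.

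\subsection{Statement of the main theorem}

Throughout, $\KK$ is $\RR$ or $\CC$, and $n,m,d,\alpha$ are positive integers.

\begin{definition}\label{def:leaf}
Let $D_1,\dots,D_n$ be commuting vector fields on $\KK^{n+m}$ whose coefficients are polynomials of degree at most $\alpha$, and assume that they are linearly independent at a point $p$. The \emph{leaf} at $p$ is the germ $\cL$ of the $n$-dimensional analytic manifold through $p$ to which they are tangent. For polynomials $P=(P_1,\dots,P_n)$ on $\KK^{n+m}$, a solution $z\in\cL$ of $P=0$ is \emph{nondegenerate} if $\det(D_jP_i)(z)\neq0$.
\end{definition}

We write
\[
b(n,m,s)=(m+2)\,\bigl(6n(m+2)s\bigr)^{n+m}.
\]

\begin{theorem}\label{thm:main}
Let $\cL$ be a leaf as in Definition~\ref{def:leaf}. For every $d$, there is a neighborhood $U$ of $p$ in $\cL$ such that the following holds for all polynomials $P_1,\dots,P_n$ over $\KK$ of degree at most $d$.
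\begin{itemize}
\item[(real)] If $\KK=\RR$, then $P=0$ has at most $b(n,m,d+\alpha)$ nondegenerate solutions in $U$.
\item[(cpx)] If $\KK=\CC$, then $P=0$ has at most $b(2n,2m,d+\alpha)$ isolated solutions in $U$, counted with multiplicity.
\end{itemize}
\end{theorem}

The essential point is that $U$ does not depend on $P$. The theorem therefore bounds the number of solutions converging to $p$ in any family of systems, whatever the dimension of the solution set in the limit. The exponent $n+m$ of $d$ in (real) cannot be lowered; see Example~\ref{ex:sharp}.

\subsection{Motivation from Noetherian functions}\label{subsec:noeth}

Analytic functions $\varphi=(\varphi_1,\dots,\varphi_m)$ of $x\in\KK^n$ form a \emph{Noetherian chain} of degree $\alpha$ if $\partial\varphi_i/\partial x_j=g_{ij}(x,\varphi(x))$ for polynomials $g_{ij}$ of degree at most $\alpha$. A \emph{Noetherian function} of degree at most $d$ is a function $P(x,\varphi(x))$ with $\deg P\le d$. The vector fields
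\begin{equation}\label{eq:chain}
D_j=\frac{\partial}{\partial x_j}+\sum_{i=1}^m g_{ij}(x,w)\frac{\partial}{\partial w_i},\qquad j=1,\dots,n,
\end{equation}
are tangent to the graph $w=\varphi(x)$. We call the chain \emph{integrable} if they commute. For instance, a union of univariate chains in separate variables is integrable. After adding variables and polynomial equations, this covers systems composed of exponential, logarithmic, trigonometric, and elliptic functions, away from their singularities.

In the early 1980s, Khovanskii conjectured that the number of isolated solutions converging to a point, in an analytic family of Noetherian systems, has an effective bound in terms of $n,m,d,\alpha$; see \cite{GK,BN15} for the history. Gabrielov~\cite{Gab95} proved this for Pfaffian, that is, triangular, chains. His bound contains the factor $2^{m(m-1)/2}$. He also found a singly exponential bound for $n=1$~\cite{Gab99}. Gabrielov and Khovanskii~\cite{GK} treated all $n$, assuming that the point is an \emph{isolated} solution of the limit system. Their bound has order $d^{2(n+m)}$ in $d$. Binyamini and Novikov~\cite{BN15} removed this assumption for families whose dependence on the parameter is itself Noetherian, and obtained the doubly exponential bound
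\[
\bigl(\max\{d,\alpha\}(n+m)\bigr)^{(n+m)^{O(n)}}.
\]
The existence of an effective bound in general was proved by Binyamini~\cite{Bin24}.

For integrable chains, Theorem~\ref{thm:main} gives the bound $((n+m)(d+\alpha))^{O(n+m)}$, with no assumption on the family. For arbitrary chains, we prove the following.

\begin{theorem}\label{thm:noeth}
Let $\varphi$ be a Noetherian chain of degree $\alpha$ near a point of $\CC^n$, and let
\begin{equation}\label{eq:delta}
\delta=\tfrac12(m+1)(\alpha-1)\bigl(2\alpha(n+m+2)-2m-2\bigr)^{2m+2}+\alpha(n+2)-1 .
\end{equation}
For every $d$, the point has a neighborhood in which any $n$ Noetherian functions of degree at most $d$ have at most
\[
(2m+2)\,\max\bigl\{3\delta+2,\ 24n(m+1)(d+\alpha)\bigr\}^{2(n+m)}
\]
isolated common zeros, counted with multiplicity.
\end{theorem}

Both the exponent $2(n+m)$ and the quantity $\delta$ already occur in the bound of \cite[Theorem~1]{GK} for isolated intersections. Thus the non-isolated case admits a bound of the same shape.

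\subsection{Application to real algebraic geometry}

Let $A\in\RR^{n\times r}$ and $y\in\RR^n$, and let $B\in\RR^{r\times n}$ have rank $n$, where $r=n+k$ and $k\ge1$. As in \cite{MFRCSD}, we write $(x^B)_j=x_1^{b_{j1}}\cdots x_n^{b_{jn}}$ and consider the system
\begin{equation}\label{eq:few}
A\,x^B=y,\qquad x\in\RR^n_+,
\end{equation}
where $\RR_+$ denotes the positive reals. Improving on Khovanskii~\cite{Kho}, Bihan and Sottile~\cite{BS} showed that \eqref{eq:few} has fewer than
\begin{equation}\label{eq:BS}
\frac{e^2+3}{4}\,2^{k(k-1)/2}\,n^k
\end{equation}
nondegenerate solutions. A refinement that takes signs into account appears in~\cite{Bih26}. Bihan, Dickenstein, and Forsg{\aa}rd~\cite{BDF} obtained much smaller bounds for the multiplicity of an isolated solution, under a nondegeneracy hypothesis on Newton diagrams. The next result requires no hypothesis on the system. For $x^*\in\RR^n_+$ and $\rho>0$, let
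\[
U_\rho(x^*)=\{x\in\RR^n_+\st \|B(\ln x-\ln x^*)\|_\infty<\rho\}
\]
be the set on which every monomial is within a factor $e^\rho$ of its value at $x^*$.

\begin{theorem}[Local fewnomial bound]\label{thm:few}
\leavevmode
\begin{itemize}
\item[(fix)] For every $B$, there is $\rho>0$ such that, for all $A$, $y$, and $x^*$, system~\eqref{eq:few} has at most
\[
(k+2)\bigl(6n(k+2)+8\bigr)^k\le (k+2)(6k+20)^k\,n^k
\]
nondegenerate solutions in $U_\rho(x^*)$.
\item[(uni)] For every $r$, there is $\rho>0$ such that, for all $B$, $A$, $y$, and $x^*$, system~\eqref{eq:few} has at most
\[
(r+2)\bigl(6r(r+2)+8\bigr)^r=2^{O(r\log r)}
\]
nondegenerate solutions in $U_\rho(x^*)$.
\end{itemize}
\end{theorem}

The bound in (fix) is smaller than \eqref{eq:BS} for all $n$ once $k\ge15$. The system $x_i^2-2x_i=\ve^2-1$, $i=1,\dots,n$, has $r=2n$ and $2^{r/2}$ solutions near $(1,\dots,1)$. Hence the exponent in (uni) is optimal up to a factor $O(\log r)$. Since $x^*$ is arbitrary, the theorem also applies to solutions that tend to the boundary of the orthant with a common leading term. We do not obtain a singly exponential bound on the whole orthant; see Section~\ref{sec:limits}.

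\paragraph{Outline of the paper.}
Section~\ref{sec:signs} expresses the number of solutions converging to a point through the signs of successive derivatives of one polynomial along one vector field (Theorem~\ref{thm:rule}), and derives Theorem~\ref{thm:main}. The degrees of these derivatives grow linearly, whereas those of the iterated Jacobians in Khovanskii's method double at each step. Section~\ref{sec:app} contains the proofs of Theorems~\ref{thm:noeth} and~\ref{thm:few}, with consequences for Betti numbers and steady states. Section~\ref{sec:limits} explains where the argument is local.

\section{Sign conditions for counting solutions}\label{sec:signs}

The argument draws on two earlier ideas. Expressing multiplicities through Euler characteristics of algebraic sets, after a generic perturbation, is due to Gabrielov~\cite{Gab99} and Gabrielov and Khovanskii~\cite{GK}. The sum over orders of tangency in Theorem~\ref{thm:rule} is modeled on the index formula of Morse~\cite{Morse} and Pugh~\cite{Pugh} for vector fields on manifolds with boundary. What we add is the choice of flow and of domain. We follow the solutions on all nearby leaves as the parameter varies, inside a domain that shrinks to $p$ and avoids the degenerate solutions. The limit system is never examined.

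\subsection{Notation}

We put $M=n+m$, move $p$ to the origin, and write $|z|$ for the Euclidean norm. The following setting covers both commuting vector fields and arbitrary Noetherian chains.

\begin{definition}\label{def:frame}
A \emph{frame of type $(n,m,\alpha,\delta)$} over $\KK$ consists of polynomial vector fields $D_1,\dots,D_n$ on $\KK^M$ of degree at most $\alpha$, an algebraic set $Y\subseteq\KK^M$ containing $0$ and defined by polynomials of degree at most $\delta$, and an analytic submersion $\pi\colon W\to\KK^m$ on an open ball $W$ centered at $0$, such that $\pi(0)=0$ and
\begin{enumerate}[(a)]
\item $Y\cap W$ is a union of fibers of $\pi$;
\item $D_1(z),\dots,D_n(z)$ is a basis of $\ker d\pi(z)$ for every $z\in Y\cap W$.
\end{enumerate}
The \emph{leaf} of the frame is $\cL=\pi^{-1}(0)$.
\end{definition}

After shrinking $W$, we assume that $\pi$ is analytic near its closure. By the theorem of Frobenius, the data of Definition~\ref{def:leaf} give a frame with $Y=\KK^M$ and $\delta=0$.

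By \emph{definable} we mean globally subanalytic, that is, definable in the o-minimal structure $\RR_{\mathrm{an}}$. We use cell decomposition, curve selection, and the fact that a definable function of $\ve$ is a convergent Puiseux series for small $\ve>0$; see \cite{vdD86,vdD98}. We also need two quantitative facts.

\begin{itemize}
\item[(eul)] Definable sets have an Euler characteristic $\chi$ that is additive over finite disjoint unions and agrees with the usual one on compact sets. It equals $-1$ for an open interval and $0$ for a half-open interval. If $f\colon X\to Z$ is definable, then the sets $Z_e=\{u\in Z\st\chi(f^{-1}(u))=e\}$ are definable, only finitely many are nonempty, and $\chi(X)=\sum_e e\,\chi(Z_e)$ \cite[Chapter~4]{vdD98}.
\item[(mil)] If a subset of $\RR^M$ is given by polynomial inequalities $f_1\ge0,\dots,f_s\ge0$ with $\sum_i\deg f_i\le L$, then the sum of its Betti numbers is at most $\frac12(L+2)(L+1)^{M-1}$ \cite[Theorem~3]{Milnor}.
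\end{itemize}

\subsection{Families of systems}\label{subsec:families}

In this subsection and the next, we fix a real frame and a family $P(z,\ve)=(P_1,\dots,P_n)$. Here the $P_i$ are polynomials in $z$ of degree at most $d$, with coefficients that are analytic in $\ve$ near an interval $[0,\ve_0]$. Degrees always refer to $z$. We decrease $\ve_0>0$ when needed, and assume that $|z|^2\le\ve_0$ implies $z\in W$. Let
\[
J(z,\ve)=\det(D_jP_i).
\]

\begin{definition}
A \emph{branch} is a germ, as $\ve\to0^+$, of a continuous curve $z(\ve)\in\cL$ such that $z(\ve)\to0$, $P(z(\ve),\ve)=0$, and $J(z(\ve),\ve)\neq0$.
\end{definition}

\begin{lemma}\label{lem:branches}
The number of branches is finite. After a substitution $\ve\mapsto\ve^q$, which preserves this number, there is an integer $K_0\ge 1$ such that every branch satisfies $|z(\ve)|=O(\ve)$ and $|J(z(\ve),\ve)|\ge\ve^{K_0}$ for small $\ve>0$.
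\end{lemma}

\begin{proof}
The set $\{(z,\ve)\in\cL\times(0,\ve_0)\st P=0,\ J\neq0\}$ is definable. Its fibers over $\ve$ are discrete and hence finite. For small $\ve$, it is therefore a disjoint union of finitely many graphs of continuous definable maps, and each branch is the germ of one of them. Along a branch, $z$ is a Puiseux series tending to $0$, and $J$ is a nonzero Puiseux series.
\end{proof}

We assume from now on that this substitution has been made. Define the vector field
\[
\xi=J\Bigl(J\,\frac{\partial}{\partial\ve}+\sum_{j=1}^n a_jD_j\Bigr),
\qquad a=-\adj\bigl((D_jP_i)_{i,j}\bigr)\,\frac{\partial P}{\partial\ve}.
\]
Then $\xi P_i=0$ for all $i$, and $\xi\ve=J^2$. The set
\[
X=\{(z,\ve)\in\RR^M\times(0,\ve_0)\st P=0,\ J\neq0\}
\]
is an analytic manifold of dimension $m+1$, and $v=\xi/J^2$ is tangent to it.

\begin{lemma}\label{lem:curves}
Let $u\in\pi(Y\cap W)$ and $C_u=\{(z,\ve)\in X\st z\in W,\ \pi(z)=u\}$. Then $C_u\subseteq Y\times(0,\ve_0)$, and every connected component of $C_u$ is the graph of an analytic map on an open interval of $\ve$. Differentiation along this graph with respect to $\ve$ is given by $v$.
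\end{lemma}

\begin{proof}
The inclusion is condition (a). By (b) and $J\ne0$, the map $z\mapsto(\pi(z),P(z,\ve))$ has an invertible differential at each point of $C_u$. Hence $C_u$ is an analytic curve on which $\ve$ is a local coordinate. In particular, $\ve$ is strictly monotone on each component. Finally, $v\pi=0$ on $C_u$ by (b), while $vP=0$ and $v\ve=1$.
\end{proof}

We now define the shrinking domain. Fix an integer $K>2K_0+1$. For $c\in\RR_+^{m+2}$, put
\begin{equation}\label{eq:h}
\eta_c(\ve)=\sum_{i=0}^{m+1}c_i\,\ve^{K+i},\qquad
h=(\ve-|z|^2)\,J^2-\eta_c(\ve),\qquad h_j=\xi^jh .
\end{equation}
Since $\eta_c(\ve)>0$ for $\ve>0$, we have
\begin{equation}\label{eq:trap}
h(z,\ve)\ge0\quad\Longrightarrow\quad J(z,\ve)\neq0\ \text{ and }\ |z|^2<\ve .
\end{equation}
On the other hand, Lemma~\ref{lem:branches} and the choice of $K$ give $h>0$ along every branch, for small $\ve$.

\begin{lemma}\label{lem:generic}
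For almost all $c$, the sequence $h_0,\dots,h_{m+1}$ has a nonzero term at every point of $X$. Its first nonzero term has the same position and sign as the first nonzero term of $h,vh,v^2h,\dots$
\end{lemma}

\begin{proof}
Write $H=(\ve-|z|^2)J^2$, so that $v^jh=v^jH-\eta_c^{(j)}(\ve)$. The Wronskian of $\ve^K,\dots,\ve^{K+m+1}$ does not vanish for $\ve>0$. Hence each point of $X$ determines a unique $c\in\RR^{m+2}$ for which $h,vh,\dots,v^{m+1}h$ all vanish at that point. This defines a smooth map $X\to\RR^{m+2}$. Its image has measure zero because $\dim X=m+1$, and we take $c$ outside the image.

By induction on $j$, the function $\xi^jh$ on $X$ equals $J^{2j}v^jh$ plus a linear combination of the $v^ih$ with $i<j$, with analytic coefficients. Both assertions follow.
\end{proof}

\begin{lemma}\label{lem:degree}
For $0\le j\le m+1$, we have $\deg h_j\le 2n(m+2)(d+\alpha-1)+2$.
\end{lemma}

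\begin{proof}
Let $E=n(d+\alpha-1)$. Each $D_j$ raises degrees by at most $\alpha-1$. Hence $\deg J\le E$ and $\deg a_j\le(n-1)(d+\alpha-1)+d=E-\alpha+1$. It follows that $\xi$ raises degrees by at most $2E$. Since $\deg h\le2E+2$, we get $\deg h_j\le 2(j+1)E+2$.
\end{proof}

\subsection{A rule of signs}

Fix $c\in\RR_+^{m+2}$ as in Lemma~\ref{lem:generic}. For $0<\ve<\ve_0$ and $0\le j\le m+1$, let
\[
S_j(\ve)=\{z\in Y\st P=0,\ h_0=\dots=h_{j-1}=0,\ h_j>0\ \text{ at }(z,\ve)\}.
\]
These sets are semialgebraic. Neither the map $\pi$ nor the leaf $\cL$ appears in the conditions that define them.

\begin{theorem}[Rule of signs]\label{thm:rule}
For all sufficiently small $\ve>0$, the number $N$ of branches satisfies
\[
N=\sum_{j=0}^{m+1}\chi\bigl(S_j(\ve)\bigr).
\]
\end{theorem}

\begin{proof}
Let $S(\ve)$ be the disjoint union of the $S_j(\ve)$, and define
\begin{align*}
\Omega&=\{(z,\ve)\in Y\times(0,\ve_0)\st P=0,\ h\ge0\},\\
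\Omega'&=\{(z,\ve)\in\Omega\st z\in S(\ve)\}.
\end{align*}
Both sets are definable. By \eqref{eq:trap}, they lie in $X\cap(W\times(0,\ve_0))$. The set $\Omega$ is bounded, and closed in $\RR^M\times(0,\ve_0)$, so the projection $\Omega\to(0,\ve_0)$ is proper. We compute $\chi(\Omega')$ in two ways.

\emph{Projection to $\ve$.} By (eul), we may decrease $\ve_0$ so that $\chi(S(\ve))$ is constant on $(0,\ve_0)$. Then
\begin{equation}\label{eq:first}
\chi(\Omega')=-\chi(S(\ve)).
\end{equation}

\emph{Projection to the space of leaves.} Let $\Omega_u$ and $\Omega'_u$ be the fibers of the map $(z,\ve)\mapsto\pi(z)$ over $u\in\pi(Y\cap W)$. By Lemma~\ref{lem:curves}, $\Omega_u=C_u\cap\{h\ge0\}$. This set has finitely many connected components, and each component $\Gamma$ is a graph over an interval $I$, possibly a single point. By properness, $I$ is closed in $(0,\ve_0)$.

Consider a point of $\Gamma$. By Lemmas~\ref{lem:curves} and~\ref{lem:generic}, the restriction of $h$ to $C_u$ is nonzero for slightly larger values of $\ve$. Its sign there is that of the first nonzero $h_j$ at the point. So the point belongs to $\Omega'$ if and only if $\Gamma$ continues to larger values of $\ve$. In other words, $\Gamma\cap\Omega'$ is the graph over $I$ with the maximum of $I$ removed, if there is one. There are two cases.
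\begin{itemize}
\item If $\inf I>0$, then the remaining interval is half-open or empty. Hence $\chi(\Gamma\cap\Omega')=0$.
\item If $\inf I=0$, then the remaining interval is open and nonempty. Hence $\chi(\Gamma\cap\Omega')=-1$.
\end{itemize}
In the second case, \eqref{eq:trap} gives $z\to0$ along $\Gamma$ as $\ve\to0$. Since $\pi$ is constant on $\Gamma$, it follows that $u=\pi(0)=0$. Thus the germ of $\Gamma$ is a branch. Conversely, every branch lies in $\Omega_0$ for small $\ve$, and hence in a component with $\inf I=0$. Distinct branches lie in distinct components, because the components are graphs.

We have shown that $\chi(\Omega'_0)=-N$ and that $\chi(\Omega'_u)=0$ for $u\ne0$. By (eul), $\chi(\Omega')=-N$. Comparison with \eqref{eq:first} completes the proof.
\end{proof}

\begin{example}
On $\RR^2$, take $D=\partial/\partial x$, $\pi(x,w)=w$, and $P=x^2-w-s\ve^2$ with $s=\pm1$. Then $J=2x$ and $v=\partial/\partial\ve+(s\ve/x)\,\partial/\partial x$. For small $\ve$, the set $\{P=0,\ h\ge0\}$ consists of two closed arcs of a parabola. At their outer endpoints $vh\sim4\ve$, and at their inner endpoints $vh\sim 8s\ve^2$. For $s=1$, the set $S(\ve)$ contains all four endpoints, and its Euler characteristic $2$ counts the branches $x=\pm\ve$. For $s=-1$, it consists of two half-open arcs, and there is no branch.
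\end{example}

\begin{corollary}\label{cor:branches}
Let $\Delta=\max\{\delta,\ 2n(m+2)(d+\alpha-1)+2\}$. Put $\ell=n+m$ if $d>1$, and $\ell=m$ if $d=1$. Then the number of branches is at most
\begin{equation}\label{eq:bound}
(m+2)(3\Delta+2)^{\ell}.
\end{equation}
\end{corollary}

\begin{proof}
Fix a small $\ve>0$ and let $Z_j=\{z\in Y\st P=0,\ h_0=\dots=h_{j-1}=0\}$. Then
\[
\chi(S_j(\ve))=\chi(Z_j\cap\{h_j\ge0\})-\chi(Z_j\cap\{h_j=0\}).
\]
Both sets on the right are compact by \eqref{eq:trap}. By Lemma~\ref{lem:degree}, all polynomials involved have degree at most $\Delta$. We replace the equations $f_i=0$ defining either set by the single inequality $-\sum f_i^2\ge0$. Then (mil) applies with $L=3\Delta$ and gives $|\chi(S_j(\ve))|\le(3\Delta+2)^{n+m}$.

Suppose that $d=1$ and $S(\ve)\neq\emptyset$. Then $J(\cdot,\ve)$ is not identically zero, so the linear parts of the $P_i(\cdot,\ve)$ are independent. We may thus apply (mil) in the affine space $\{P=0\}$, which has dimension $m$. In both cases, the bound follows from Theorem~\ref{thm:rule}.
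\end{proof}

\subsection{Uniform bounds}

The bound \eqref{eq:bound} does not depend on how the coefficients vary with $\ve$. This allows us to pass from families to neighborhoods.

\begin{proposition}\label{pro:uniform}
Consider a frame of type $(n,m,\alpha,\delta)$ over $\KK$. For every $d$, there is a neighborhood $U$ of $0$ in $\cL$ with the following property, for all $P_1,\dots,P_n$ of degree at most $d$.
\begin{enumerate}[(i)]
\item If $\KK=\RR$, then the number of nondegenerate solutions of $P=0$ in $U$ is at most \eqref{eq:bound}.
\item If $\KK=\CC$, then the number of isolated solutions in $U$, counted with multiplicity, is at most \eqref{eq:bound} with $(n,m)$ replaced by $(2n,2m)$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) Let $N$ be an integer larger than \eqref{eq:bound}. Let $T$ be the set of tuples $(P,z^1,\dots,z^N)$ such that $P$ has degree at most $d$ and coefficients in $[-1,1]$, and the $z^i\in\cL$ are distinct nondegenerate solutions of $P=0$. This set is definable. Any system can be rescaled to have coefficients in $[-1,1]$. So if no neighborhood has the required property, then by compactness the closure of $T$ contains a point $(P^0,0,\dots,0)$.

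By curve selection and a substitution $\ve\mapsto\ve^q$, there is a curve that is analytic at $\ve=0$, starts at this point, and lies in $T$ for small $\ve>0$. Its first component is a family as in Subsection~\ref{subsec:families} with at least $N$ branches. This contradicts Corollary~\ref{cor:branches}.

(ii) Identify $\CC^M$ with $\RR^{2M}$. The real vector fields $z\mapsto D_j(z)$ and $z\mapsto\sqrt{-1}\,D_j(z)$, together with $Y$ and $\pi$, form a real frame of type $(2n,2m,\alpha,\delta)$. Let $U$ be an open neighborhood given by (i) for this frame. A nondegenerate complex solution of $P=0$ is a nondegenerate real solution of $\operatorname{Re}P=\operatorname{Im}P=0$. Hence the bound holds for nondegenerate solutions.

Now take finitely many isolated solutions in $U$, of total multiplicity $\mu$. For a small generic $e\in\CC^n$, they split into $\mu$ nondegenerate solutions of $P=e$ in $U$. So $\mu$ satisfies the same bound.
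\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Proposition~\ref{pro:uniform} with $Y=\KK^M$ and $\delta=0$. In the real case,
\[
3\Delta+2=6n(m+2)(d+\alpha-1)+8\le6n(m+2)(d+\alpha).
\]
In the complex case, the same inequality holds with $(2n,2m)$ in place of $(n,m)$.
\end{proof}

\begin{example}[Sharpness in the degree]\label{ex:sharp}
Let $\varphi_i(x)=e^{\lambda_ix_1}$, where $\lambda_1,\dots,\lambda_m\in\RR$ are linearly independent over $\mathbb Q$. This chain is integrable, with $\alpha=1$. The polynomials of degree at most $d$ in $x_1,\varphi_1,\dots,\varphi_m$ form the solution space of a linear differential equation of order $L=\binom{d+m+1}{m+1}$, with constant coefficients and real characteristic roots. By Rolle's theorem, a nonzero element has at most $L-1$ real zeros, counted with multiplicity. Hence there is an element $P_1$ with simple zeros at any $L-1$ prescribed points. For $i\ge2$, let $P_i$ be a polynomial in $x_i$ with $d$ simple zeros near $0$. We obtain
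\[
(L-1)\,d^{n-1}\ge d^{n+m}/(m+1)!
\]
nondegenerate solutions in an arbitrarily small neighborhood of the origin.
\end{example}

\section{Applications}\label{sec:app}

\subsection{Noetherian functions}

For a chain that is not integrable, we use the following result of Gabrielov and Khovanskii \cite[Theorem~4]{GK}, in the form stated in \cite[Section~2.1]{BN15}. The union $Y\subseteq\CC^{n+m}$ of all $n$-dimensional integral manifolds of the fields \eqref{eq:chain} is an algebraic set, defined by polynomials whose degrees do not exceed the number $\delta$ in \eqref{eq:delta}.

\begin{proof}[Proof of Theorem~\ref{thm:noeth}]
After a translation, the point is $0$ and $\varphi(0)=0$. By Proposition~\ref{pro:uniform}(ii), it suffices to complete the $D_j$ and $Y$ to a frame. The composition of flows
\[
\Phi(x,u)=\exp(x_nD_n)\circ\dots\circ\exp(x_1D_1)(0,u)
\]
is biholomorphic on a small polydisc. Let $\pi$ be the $u$-component of $\Phi^{-1}$.

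A trajectory of $D_j$ through a point of $Y$ stays locally in an integral manifold. Since $Y$ is algebraic, the whole trajectory lies in $Y$. Hence $\Phi(x,u)\in Y$ if and only if $(0,u)\in Y$, which proves (a).

An integral manifold is locally a graph over $x$. The bracket $[D_i,D_j]$ is tangent to it and has no $x$-component, so the bracket vanishes on $Y$. Along trajectories in $Y$, the flow of $D_i$ therefore carries $D_j$ to itself. Thus $\partial\Phi/\partial x_j=D_j\circ\Phi$ wherever $\Phi\in Y$, which proves (b). The leaf of this frame is the germ of the graph of $\varphi$, since both are integral manifolds through $0$.
\end{proof}

The uniformity in Theorem~\ref{thm:main} also controls local topology.

\begin{corollary}\label{cor:betti}
Let $\varphi$ be a real integrable Noetherian chain of degree $\alpha$ near $0\in\RR^n$. For every $d$, there is $\rho_0>0$ with the following property. For any Noetherian functions $f_1,\dots,f_s$ of degree at most $d$ and any $0<\rho<\rho_0$, the sum of the Betti numbers of
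\[
F=\{x\st f_1(x)=\dots=f_s(x)=0,\ |x|\le\rho\}
\]
is at most $b(n,m,2d+2\alpha)$.
\end{corollary}

\begin{proof}
We follow Milnor's argument for polynomials~\cite{Milnor}. Choose $\rho_0$ such that the graph of $\varphi$ over $|x|\le\rho_0$ lies in the neighborhood given by Theorem~\ref{thm:main} for the degree $2d+\alpha-1$. For $\lambda>0$ and $\rho<\rho'<\rho_0$, let
\[
Q=\lambda\sum_i f_i^2+|x|^2,\qquad G=\{x\st |x|\le\rho_0,\ Q(x)\le\rho'^2\}.
\]
For generic $\rho'$, the boundary $\partial G$ is a compact smooth hypersurface, and a generic linear form restricts to a Morse function on it. Let $e_1,\dots,e_{n-1}$ be a basis of the kernel of this form. The critical points are nondegenerate solutions of
\[
Q=\rho'^2,\qquad\partial_{e_1}Q=\dots=\partial_{e_{n-1}}Q=0,
\]
a Noetherian system of degree at most $2d+\alpha-1$. By Theorem~\ref{thm:main}, the Morse inequalities, and Alexander duality, the stated bound holds for $G$. Taking sequences $\lambda\uparrow\infty$ and $\rho'\downarrow\rho$, we obtain decreasing compact sets $G$ with intersection $F$. The bound passes to $F$ by the continuity of \v{C}ech cohomology.
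\end{proof}

In particular, Milnor fibers of functions over an integrable chain have singly exponential total Betti number, also at non-isolated singularities. The complex case follows by separating real and imaginary parts.

\subsection{Generalized polynomial equations}

For system~\eqref{eq:few}, both the vector fields and the equations have degree one. When $d=\alpha=1$ and $\delta=0$, the bound \eqref{eq:bound} reads
\begin{equation}\label{eq:linear}
(m+2)\bigl(6n(m+2)+8\bigr)^m .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:few}]
Dividing $x$ componentwise by $x^*$ replaces $A$ by $A\diag((x^*)^B)$. So we may assume that $x^*=(1,\dots,1)$.

(fix) The vector fields $D_i=\sum_{j=1}^r b_{ji}\,w_j\,\partial/\partial w_j$, $i=1,\dots,n$, on $\RR^r$ commute. They are independent at $(1,\dots,1)$ because $B$ has rank $n$. The embedding $x\mapsto w=x^B$ parametrizes their leaf and turns \eqref{eq:few} into $Aw=y$. The frame depends only on $B$. Now apply Proposition~\ref{pro:uniform}(i) and \eqref{eq:linear} with $m=k$.

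(uni) On $\RR^r\times\RR^r$, take $D_j=\partial/\partial u_j+w_j\,\partial/\partial w_j$ for $j=1,\dots,r$, with the leaf $w_j=e^{u_j}$ at $u=0$. This frame depends only on $r$. Choose $Z\in\RR^{k\times r}$ with $\ker(Z)=\im(B)$. The map $x\mapsto(B\ln x,\,x^B)$ is a bijection from the solutions of \eqref{eq:few} to the solutions, on the graph $w=e^u$, of the $r$ affine equations
\[
Zu=0,\qquad Aw=y.
\]
In either description, a solution is nondegenerate if and only if $A\diag(x^B)$ is injective on $\im(B)$. Now apply Proposition~\ref{pro:uniform}(i) and \eqref{eq:linear}, with both $n$ and $m$ replaced by $r$.
\end{proof}

With Proposition~\ref{pro:uniform}(ii), the proof of (fix) also applies to Laurent polynomials with complex coefficients. It shows that, for a fixed support, at most $(2k+2)(24n(k+1)+8)^{2k}$ isolated solutions, counted with multiplicity, can converge to a given point of $(\CC\setminus\{0\})^n$. That point need not be an isolated solution of the limit system.

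\subsection{Power-law systems}

A reaction network with $n$ species, $r$ reactions, and power-law kinetics gives the system $\dot x=f_\kappa(x)=N\diag(\kappa)\,x^V$. Here $N\in\RR^{n\times r}$, $V\in\RR^{r\times n}$, and $\kappa\in\RR^r_+$; see \cite[Section~3.1]{MFRCSD}. The compatibility classes are the intersections of $\RR^n_+$ with the cosets of $S=\im(N)$. A steady state is nondegenerate if the Jacobian matrix of $f_\kappa$ is injective on $S$ at that state. When the sign condition of \cite{MFRCSD} fails, several steady states may lie close together. Their number is limited as follows.

\begin{corollary}\label{cor:crn}
Let $t=n+r$. There is $\rho>0$, depending only on $t$, such that the following holds for all $N$, $V$, $\kappa$, and $x^*\in\RR^n_+$. A compatibility class contains at most
\[
(t+2)\bigl(6t(t+2)+8\bigr)^t
\]
nondegenerate steady states at which all concentrations and reaction rates differ from their values at $x^*$ by a factor less than $e^\rho$.
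\end{corollary}

\begin{proof}
Let the rows of $Z$ be a basis of $S^\perp$, and let the rows of $N'$ be a basis of the row space of $N$. The steady states in the class of $x'$ are the solutions of the $n$ equations $Zx=Zx'$ and $N'\diag(\kappa)x^V=0$. This is a system \eqref{eq:few} in the $t$ monomials $(x,x^V)$, and the two notions of nondegeneracy agree. Apply (uni) in Theorem~\ref{thm:few}.
\end{proof}

Thus at most $2^{O(t\log t)}$ nondegenerate steady states in one class bifurcate from a positive steady state, even if it lies on a continuum of steady states and the kinetic orders are perturbed along with the rate constants.

\section{Limits of the method}\label{sec:limits}

The neighborhoods in our theorems come from a compactness argument, and we have no estimate of their size. In particular, the results do not improve \eqref{eq:BS} on the whole positive orthant.

Locality enters the proof of Theorem~\ref{thm:rule} at one place: a trajectory that stays in $\Omega$ as $\ve\to0$ converges to $p$, and so it lies on the given leaf. In a domain that does not shrink, trajectories on other leaves also persist. The computation then gives the integral, with respect to $\chi$, of their number over the space of leaves. This integral does not by itself bound the number on a single leaf. Whether the total number of nondegenerate positive solutions of \eqref{eq:few} is at most $2^{O(r\log r)}$ remains open. Theorem~\ref{thm:few} shows that a counterexample cannot consist of solutions that split off from one point.

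\end{document}
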